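# The dynamical phase transition of the Ising model is local

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the ferromagnetic Ising model on sparse graphs with possibly unbounded degrees. We prove that, on large-set expanders with uniformly integrable degrees, the mixing time becomes exponential exactly at the critical temperature of the local limit. For preferential attachment models with $\delta>0$, we identify the mixing time as $(\cosh\beta)^{(1+o(1))\Delta_n}$ up to and including the critical point, where $\Delta_n$ is the maximal degree. Beyond that point it is $e^{\Theta(n)}$. Behind these results is a two-sided bound valid on every finite graph: the logarithm of the mixing time is comparable to the expected cutwidth of the random-cluster configuration. The comparison holds up to a small change of temperature, and up to logarithmic factors that disappear when the cutwidth is linear.

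## 1 Introduction

The local limit of a sparse network determines many of its equilibrium properties. Dembo and Montanari [8] showed this for the Ising pressure on locally tree-like graphs. For the percolation threshold on expanders it is due to Benjamini, Nachmias and Peres [3] and to Alimohammadi, Borgs and Saberi [1]. Ray's thesis [23], together with [12, 18, 19], carries out this programme for preferential attachment models and finds their percolation threshold and Ising critical temperature. In this paper, we ask whether the local limit also determines how long the network takes to *reach* equilibrium.

**Glauber dynamics.** Let $G=(V,E)$ be a loopless multigraph with $n\ge2$ vertices, $M$ edges and maximal degree $\Delta$. Put $N=n+M$. The Ising measure at inverse temperature $\beta>0$ is
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big),\qquad\sigma\in\{-1,+1\}^V.$$
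Glauber dynamics resamples every spin at rate one from its conditional law given the others. Its Dirichlet form is $\mathcal E(f)=\sum_v\mathbb E\,\mathrm{Var}(f\mid\sigma_{V\setminus v})$, and its relaxation time is $T_{\rm rel}=\sup_f\mathrm{Var}(f)/\mathcal E(f)$. The mixing time $T_{\rm mix}$ is the first time at which the total variation distance to $\mu$ is at most $1/4$ from every start. Recall that $T_{\rm mix}\ge T_{\rm rel}\log2$.

**Earlier work.** Mossel and Sly [21] proved rapid mixing when $(\Delta-1)\tanh\beta<1$, and polynomial mixing on Erdős–Rényi graphs throughout the high-temperature phase. Exponential lower bounds and metastability are known for random regular graphs, Erdős–Rényi graphs and, at low temperature, configuration models [7, 9, 13]. For random graphs with unbounded degrees, Blanca and Gheissari [6] proved a lower bound $e^{\Omega(\Delta)}$.

On general graphs, Berger, Kenyon, Mossel and Peres [5] bounded the relaxation time exponentially in the cutwidth of $G$. An expander has linear cutwidth, so this bound cannot detect the transition. We show that the cutwidth of a *random* subgraph does detect it, and that it gives a lower bound as well.

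**Organisation of the paper.** In Section 2, we state our results and explain the ideas of the proofs. Section 3 collects preliminary results. We prove the upper bounds on the mixing time in Section 4, and the lower bound in Section 5. Section 6 establishes locality, and Section 7 treats preferential attachment models.

## 2 Main results

A sequence $(G_n)$, where $G_n$ has $n$ vertices, *converges locally* to a random rooted graph $(G_\infty,o)$ if, for every $R$, the $R$-neighbourhood of a uniform vertex converges in law to that of $o$. It is a sequence of *large-set expanders* if $|E(G_n)|=O(n)$ and, for every $\eta>0$, there is $\alpha>0$ with the following property: for large $n$, at least $\alpha|S|$ edges leave each vertex set $S$ with $\eta n\le|S|\le n/2$.

Let $\langle\sigma_v\rangle^+_R$ be the mean of $\sigma_v$ when all spins at distance $R$ from $v$ are fixed to $+1$. It is non-increasing in $R$. Define
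$$\zeta(\beta)=\lim_{R\to\infty}\mathbb E\langle\sigma_o\rangle^+_R,\qquad\beta_c(G_\infty)=\inf\{\beta:\zeta(\beta)>0\}.$$

**Theorem 2.1 (Locality of the dynamical transition).** *Let $G_n$ converge locally to $(G_\infty,o)$.*

*(a) If the degree of a uniform vertex is uniformly integrable and $\beta<\beta_c(G_\infty)$, then $T_{\rm mix}=e^{o(n)}$.*

*(b) If the $G_n$ are large-set expanders and $\beta>\beta_c(G_\infty)$, then $T_{\rm mix}=e^{\Theta(n)}$.*

The limit need not be a tree. By passing to subsequences, the theorem also holds with high probability (whp) for random graphs that satisfy its hypotheses in probability.

Next, fix $m\ge2$ and $\delta>-m$. The graph $\mathrm{PA}_n(m,\delta)$ starts from two vertices joined by $m$ edges. Each later vertex sends $m$ edges, one after another, to earlier vertices, chosen proportionally to their current degree plus $\delta$. This is model (d) of [23]. Put $\tau=3+\delta/m$ and
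$$\pi_c=\frac{\delta}{2\big(m(m+\delta)+\sqrt{m(m-1)(m+\delta)(m+1+\delta)}\big)}\quad\text{for }\delta>0,$$
and $\pi_c=0$ for $\delta\le0$. The inverse critical temperature found in [19, 23] is $\beta_c=\operatorname{artanh}\pi_c$.

**Theorem 2.2 (Mixing time on preferential attachment models).** *Let $\Delta_n$ be the maximal degree of $\mathrm{PA}_n(m,\delta)$.*

*(a) If $\delta>0$ and $0<\beta\le\beta_c$, then whp*
$$\big|\log T_{\rm mix}-\Delta_n\log\cosh\beta\big|\le n^{1/\tau}(\log n)^7.$$

*(b) If $\beta>\beta_c$, then there are $c,C>0$ such that whp $cn\le\log T_{\rm mix}\le Cn$.*

Since $\Delta_n/n^{1/(\tau-1)}$ has an almost surely positive and finite limit [25, Section 5.3], the error in (a) is polynomially smaller than the main term.

We now turn to arbitrary graphs. Put $w=e^{2\beta}-1$. The *random-cluster measure* $\phi_\beta$ gives a set $\omega\subseteq E$ of open edges a probability proportional to $w^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ counts the clusters of $(V,\omega)$. Let $d_\omega(S)$ be the number of open edges leaving $S$. The *cutwidth* of $\omega$ is
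$$\mathrm{cw}(\omega)=\min_{v_1,\dots,v_n}\ \max_i\ d_\omega(\{v_1,\dots,v_i\}),$$
where the minimum is over orderings of $V$. Let $W(\beta)$ be its mean under $\phi_\beta$, and write $\Lambda(x)=1+\log_+(N/x)$.

**Theorem 2.3 (Mixing time and random-cluster cutwidth).** *Let $0<\varepsilon\le\min\{1,\beta/2\}$, and put $W_-=W(\beta-\varepsilon)$ and $W_+=W(\beta+\varepsilon)+\varepsilon^{-1}\log N$. For every $G$ with at least one edge,*
$$\frac{c\,\varepsilon\,W_-}{\Lambda(W_-)^4}-C\log N\ \le\ \log T_{\rm mix}\ \le\ C\,W_+\Lambda(W_+).$$
*The constants $c,C>0$ depend only on $\beta$, and are uniform on compact subsets of $(0,\infty)$.*

**Observations.**

1. For graphs with $O(n)$ edges, $\Lambda$ is bounded when the cutwidth is linear. Thus mixing is exponentially slow at $\beta$ if $W(\beta')\ge cn$ for some $\beta'<\beta$, and it is subexponential if $W(\beta'')=o(n)$ for some $\beta''>\beta$. This criterion needs neither expansion nor a local limit.
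2. The function $W$ is increasing and at most $N$. Take $\varepsilon=(\log N)^{-2}$. Then $W(\beta\pm\varepsilon)+1$ differ by a factor of at most two, except on a set of $\beta$ of measure $O(1/\log N)$. At all other $\beta$ in a compact range, $\log T_{\rm mix}$ and $W(\beta)$ agree up to polylogarithmic factors and additive terms. Both can then be estimated to this precision in polynomial time, by sampling $\omega$ [17] and approximating its cutwidth [20].
3. Subcritical percolation clusters of $\mathrm{PA}_n$ are polynomially larger than $\Delta_n$ [23, Chapter 7]. Theorem 2.2(a) shows that the mixing time is nevertheless governed by the largest degree alone, even at criticality.

**Idea of proof.** For the upper bounds, we flip one random cluster at a time, vertex by vertex, along an ordering of small width. This only controls typical configurations. To handle the worst start, we pin all spins to $+1$ and release them one by one.

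For the lower bound, a configuration of large cutwidth contains a highly connected region, described by a tangle of Robertson and Seymour [24]. The region is random and may move. We choose a scale at which distinct regions rarely merge, and show that some region persists for a very long time under the random-cluster dynamics. The spins of the persistent regions then form a slowly varying observable.

## 3 Preliminary results

Until the end of Section 5, constants $c,C$ depend only on $\beta$, and $x\preceq y$ means $x\le N^Cy$. We refer to [15] for the standard facts in the next two paragraphs.

**Edwards–Sokal coupling.** For $U\subseteq V$, let $\mu^U=\mu(\,\cdot\mid\sigma_U\equiv+1)$, with mean $\langle\cdot\rangle^U$. Let $\phi^U$ be the random-cluster measure on the graph $G/U$ in which $U$ is identified to one vertex. Call $\sigma$ *compatible* with $\omega$ if it is constant on clusters. Let $\nu^U(\sigma,\omega)\propto w^{|\omega|}$ on compatible pairs with $\sigma_U\equiv+1$. Its marginals are $\mu^U$ and $\phi^U$. Given $\sigma$, edges with agreeing ends are independently open with probability $p=w/(1+w)$. Given $\omega$, the *free* clusters, those avoiding $U$, have independent fair signs. In particular $\langle\sigma_v\rangle^U=\phi^U(v\leftrightarrow U)$.

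**Monotonicity.** Given the other edges, an edge is open with odds $w$ if its ends are connected, and with odds $w/2$ otherwise. Holley's theorem has the following consequences.

- The probability that an edge is open, given any set of other edges, lies in $[\tanh\beta,p]$. It increases with those edges and with $\beta$.
- The measure $\phi^U$ increases with $U$, and the open edges of its free clusters are dominated by $\phi$.
- For $\beta'<\beta$, the measure $\phi_\beta$ dominates the union of $\phi_{\beta'}$ and an independent percolation with parameter $\tanh(\beta-\beta')$. To see this, split each edge into parallel edges with couplings $\beta'$ and $\beta-\beta'$.

**Random-cluster dynamics.** This dynamics resamples each edge at rate one from its conditional law. It is monotone. Guo and Jerrum [17] proved that it mixes rapidly. We use [10, Theorem 4]: on a connected loopless multigraph, the discrete-time chain is within distance $b$ of equilibrium after $\lceil2nM\log(2M/b)\rceil$ steps. Components and loops evolve independently. Hence, on $G$ and on each $G/U$, the relaxation time is $\preceq1$, and the time to reach distance $b\le1/2$ is $\preceq\log(1/b)$.

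The next lemma is a form of exponential steepness [15, Section 2.5].

**Lemma 3.1 (Steepness).** *Let $f$ be increasing, and let it grow by at most one when an edge is opened. For $\beta'<\beta$, real $a$ and $k\ge0$,*
$$\phi_{\beta'}(f\ge a+k)\,\phi_\beta(f\le a)\le e^{-2(\beta-\beta')k}.$$

*Proof.* Put $\theta=e^{2(\beta-\beta')}$, so that $\theta w(\beta')\le w(\beta)$. By Holley's theorem, $\phi_\beta$ dominates the measure proportional to $\theta^f\phi_{\beta'}$. Therefore $\phi_\beta(f\le a)\le\theta^a/\phi_{\beta'}[\theta^f]\le\theta^{-k}/\phi_{\beta'}(f\ge a+k)$. ∎

**Lemma 3.2 (A hub is slow).** $T_{\rm rel}\ge(\cosh\beta)^\Delta$.

*Proof.* Let $v$ have degree $\Delta$, let $Y=\sum_{vu\in E}\sigma_u$, and let $\mathbb E'$ refer to the Ising model on $G-v$. Then
$$\mathcal E(\sigma_v)=\frac{\mathbb E'[1/\cosh\beta Y]}{\mathbb E'[\cosh\beta Y]}\le\frac1{\mathbb E'\prod_{vu\in E}(\cosh\beta+\sigma_u\sinh\beta)}\le(\cosh\beta)^{-\Delta},$$
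by the first Griffiths inequality. Since $\mathrm{Var}(\sigma_v)=1$, the claim follows. ∎

## 4 Upper bounds on the mixing time

Fix $U\subseteq V$. A *flipping scheme* assigns to each $(\sigma,\omega)$ and each free cluster $\mathcal C$ a possibly random ordering of $\mathcal C$. It may also declare failure. Flipping the spins in this order gives a path from $\sigma$ to the configuration $\sigma^{\mathcal C}$ in which $\mathcal C$ is flipped. The scheme has *load* $R\ge1$ if, for $(\sigma,\omega)\sim\nu^U$ and all $\sigma'$,
$$\mathbb E\sum_{\mathcal C}\mathbf 1\{\text{failure}\}\le N^{-A},\qquad\mathbb E\sum_{\mathcal C}\mathbf 1\{\text{no failure, the path visits }\sigma'\}\le R\,\mu^U(\sigma').$$
Here $A$ is a sufficiently large constant.

**Proposition 4.1 (From flipping schemes to mixing).** *Let $V=U_n\supset\dots\supset U_0=\varnothing$ with $|U_i|=i$. If each $U_i$ has a flipping scheme of load $R$, then $T_{\rm mix}\preceq R$.*

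We apply the proposition twice, and then prove it. Our encodings are variants of the canonical path argument in [5].

*Proof of the upper bound in Theorem 2.3, subject to Proposition 4.1.* Markov's inequality at $\beta+\varepsilon$ and Lemma 3.1 give $\phi_\beta(\mathrm{cw}>K)\le N^{-A-1}$ for $K=CW_+$. Flip each free cluster along an optimal ordering, and declare failure if its cutwidth exceeds $K$. The free clusters are dominated by $\phi_\beta$, so the bound on failure holds for every $U$.

Suppose that the path visits $\sigma'$, and let $F$ be the set of open edges on which $\sigma'$ disagrees. Then $|F|\le K$ and $\nu^U(\sigma,\omega)=w^{|F|}\nu^U(\sigma',\omega\setminus F)$. Given $\sigma'$, we can recover $(\sigma,\omega,\mathcal C)$ from $\omega\setminus F$, the set $F$, one vertex of $\mathcal C$ and its sign. Hence the load is at most
$$2n\sum_{j\le K}\binom Mjw^j\le2n\,e^{CK\Lambda(K)},\tag{4.1}$$
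which proves the bound. ∎

The second application gives the sharp constant for hubs. For $H\subseteq V$, let $D_H$ be the maximal degree outside $H$, and put
$$\mathcal K_H(t)=\sum_Q|Q|\,t^{|Q|}.$$
The sum is over the cycles $Q$ of $G/H$, including loops and pairs of parallel edges.

**Proposition 4.2 (Sharp bound in the presence of hubs).** *For every $H\subseteq V$ and $0<\varepsilon\le1$, with $t=\tanh(\beta+\varepsilon)$,*
$$\log T_{\rm mix}\le\Delta\log\cosh\beta+C\sqrt{\Delta\log N}+C\big(\mathcal K_H(t)+(D_H+\varepsilon^{-1})\log N\big)\log N.$$

*Proof subject to Proposition 4.1.* **Few cycles.** Call the clusters of $\omega$ restricted to $V\setminus H$ *blocks*. Let $r(B)$ count the edges of $G$ between a block $B$ and $H$. Open all edges touching $H$, identify $H$, and let $\rho(\omega)$ be the cyclomatic number of the result. This is an increasing function with increments at most one, and
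$$\rho=\sum_B\big[\text{cyclomatic number of }B+(r(B)-1)_+\big]+\#\{\text{edges inside }H\}.$$
Under $\phi^H_{\beta+\varepsilon}$, given the other edges, those touching $H$ dominate percolation with parameter $t$. Since $\mathbb E(\mathrm{Bin}(r,t)-1)_+\ge t^2(r-1)$, the mean of $\rho$ is at most $t^{-2}$ times the mean number of edges on open cycles of $G/H$.

Deleting an edge $e$ from the graph changes the law of the other edges by a factor of at most two. Thus the ends of $e$ are connected off $e$ with probability at most twice their spin correlation in $G/H-e$. By Fisher's bound [11], this correlation is at most the sum of $t^{|P|}$ over self-avoiding paths $P$ between them. Summing over $e$ gives $\phi^H_{\beta+\varepsilon}[\rho]\le C\mathcal K_H(t)$. By Lemma 3.1,
$$\phi^H_\beta(\rho>K)\le N^{-A-2},\qquad K=C\big(\mathcal K_H(t)+\varepsilon^{-1}\log N\big).$$
Splitting a spanning tree repeatedly at a centroid shows that, when $\rho\le K$, every block has cutwidth at most $K_1=K+D_H\log_2n$.

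Choose the chain $(U_i)$ so that it contains $H$. If $U\supseteq H$, the free clusters are blocks and are dominated by $\phi^H_\beta$, so (4.1) applies with $K_1$. It remains to treat $U\subset H$. Here $\phi^U\le\phi^H$, and we declare failure if $\rho>K$.

**The scheme.** An edge touching $H$ is *pendant* if it leads to a block with $r(B)=1$. At most $2K$ edges touching $H$ are not pendant. Let $F_0$ be the open ones among these. Deleting $F_0$ splits $\mathcal C$ into single blocks and *stars*, a star being a vertex $v\in H$ with the blocks attached to it by open pendant edges. Flip these pieces one after another, always using an optimal ordering inside a block.

For a star, list all edges of $G$ at $v$ in a fixed order $e_1,\dots,e_d$, and toss a fair coin for each open pendant edge. Flip the blocks that received heads, in increasing order of index. Then flip $v$. Then flip the remaining blocks, in decreasing order of index.

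Consider the spins at the far ends of all pendant edges of $v$ at the moment when $v$ flips. Given $\omega$ and the sign of $\mathcal C$, they are independent fair signs. Indeed, an open pendant edge has its own coin, and a closed one leads to its own free cluster. Declare failure also if a partial sum of these signs exceeds $C\sqrt{\Delta\log N}$ in absolute value. Hoeffding's inequality gives the required bound on failure.

**The load.** Visits made while flipping a piece that is a single block are bounded as in (4.1), with $2K+K_1$ in place of $K$. For a configuration $\sigma'$ visited while flipping a star, there is an index $j$ such that

- the blocks of the star behind $e_1,\dots,e_j$ have the signs prescribed by their coins;
- the block behind $e_{j+1}$ may be partly flipped;
- the later blocks of the star agree with $\sigma'_v$.

Let $O$ be the set of open pendant edges among $e_1,\dots,e_j$. Let $F$ consist of $F_0$ and the open edges outside $O$ on which $\sigma'$ disagrees, so that $|F|\le2K+K_1+1$. Then $\omega'=\omega\setminus(F\cup O)$ is compatible with $\sigma'$ and contains none of $e_1,\dots,e_j$. The coins on $O$ are determined by $\sigma'$, so the visit has mass at most
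$$2^{-|O|}\nu^U(\sigma,\omega)=w^{|F|}(w/2)^{|O|}\nu^U(\sigma',\omega').$$
As before, $\omega',F,O,v$ and the sign of $\mathcal C$ determine $(\sigma,\omega,\mathcal C)$.

The sum over $O$ contributes $(1+w/2)^j$. The sum over $\omega'$ contributes $(1+w)^{-a}\mu^U(\sigma')$, where $a$ counts the edges among $e_1,\dots,e_j$ on which $\sigma'$ agrees. Without failure, $a\ge j/2-K-C\sqrt{\Delta\log N}$. Finally,
$$\frac{1+w/2}{\sqrt{1+w}}=\cosh\beta.$$
Summing over $F$, $v$, $j$ and the sign, the load is at most $(\cosh\beta)^\Delta\exp\big(C\sqrt{\Delta\log N}+CK_1\log N\big)$. ∎

*Proof of Proposition 4.1.* Fix $U$ and a function $f$ of the spins, and put $\bar f(\omega)=\mathbb E[f\mid\omega]$. We first compare variances, in the spirit of Ullrich [26]. Opening an edge conditions the spins on an event of probability $1$ or $1/2$. Hence $(\bar f(\omega+e)-\bar f(\omega))^2\le\mathrm{Var}(f\mid\omega)$. The Poincaré inequality for the random-cluster dynamics on $G/U$ gives
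$$\mathrm{Var}(f)=\mathrm{Var}(\bar f)+\mathbb E\,\mathrm{Var}(f\mid\omega)\preceq\mathbb E\,\mathrm{Var}(f\mid\omega)\le\tfrac14\,\mathbb E\sum_{\mathcal C}\big(f(\sigma)-f(\sigma^{\mathcal C})\big)^2,$$
where the last step is the Efron–Stein inequality.

Apply Cauchy–Schwarz along each path that does not fail. A step between $\sigma'$ and $\sigma''$ carries mass at most $R\min\{\mu^U(\sigma'),\mu^U(\sigma'')\}$. Thus, for a constant $C_1$ not depending on $A$,
$$\mathrm{Var}_{\mu^U}(f)\le N^{C_1}\big(R\,\mathcal E^U(f)+N^{-A}\|f\|_\infty^2\big),\tag{4.2}$$
where $\mathcal E^U$ is the Dirichlet form of the dynamics with $U$ pinned.

The density of $\mu^{U_{i+1}}$ with respect to $\mu^{U_i}$ is at most two, and it stays so under the dynamics with $U_i$ pinned. Its variance has time derivative $-2\mathcal E^{U_i}$. For $A$ large, (4.2) shows that the variance falls below $1/(16n^4)$ in time $\preceq R$. The total variation distance is then at most $1/(8n^2)$.

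Start from all plus and release the pins one at a time, waiting this long after each release. This is a censored dynamics in the sense of [22]. Errors add, so at a time $T\preceq R$ its law is within $1/(8n)$ of $\mu$. Under the monotone coupling it lies above the ordinary chain $X^+$ started from all plus. By spin-flip symmetry, the chain $X^-$ started from all minus satisfies
$$\mathbb P(X^+_T\ne X^-_T)\le\sum_v\mathbb E X^+_T(v)\le1/4.$$
All other chains lie between these two, so $T_{\rm mix}\le T$. ∎

## 5 The lower bound

Write $W=W(\beta-\varepsilon)$ and $\kappa=c_0\varepsilon W/\Lambda(W)^4$, with $c_0$ a small constant. We may assume that $\kappa\ge C_0\log N$ for a large constant $C_0$, since otherwise there is nothing to prove. By Lemma 3.2, we may also assume that $\Delta\le W/16$.

**Proposition 5.1 (Almost conserved cluster weights).** *There are $\beta_*\in[\beta-\varepsilon,\beta]$, weights $a(\omega,\mathcal C)\ge0$ on the clusters of each $\omega$, and a function $\mathrm{err}(\omega)\ge0$ with the following properties. Here $\phi_*=\phi_{\beta_*}$ and $F(\sigma,\omega)=\sum_{\mathcal C}\sigma_{\mathcal C}\,a(\omega,\mathcal C)$.*

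*(i) Singletons have weight zero. The total weight is at most $n$, and its $\phi_*$-mean is at least $1/(8N^2)$.*

*(ii) If $\omega\subseteq\omega'$ and $\sigma$ is compatible with $\omega'$, then $|F(\sigma,\omega')-F(\sigma,\omega)|\le\mathrm{err}(\omega)+\mathrm{err}(\omega')$.*

*(iii) $\phi_*[\mathrm{err}]\preceq e^{-\kappa}$.*

*Proof of the lower bound in Theorem 2.3, subject to Proposition 5.1.* **Moving from $\beta_*$ to $\beta$.** Order the edges. For $x\in[0,1]^E$, build $\omega(x)$ sequentially, opening $e$ when $x_e$ is at most its $\phi_\beta$-probability given the earlier edges. Build $\omega^*(x)$ in the same way from $\phi_*$. Then $\omega^*(x)\subseteq\omega(x)$, and $\omega^*(x)$ decreases in $x$. The set $B_\omega=\{x:\omega(x)=\omega\}$ is a box of volume $\phi_\beta(\omega)$.

Let $\bar F(\sigma,\omega)$ be the average of $F(\sigma,\omega^*(x))$ over $x\in B_\omega$. It is again a sum of cluster signs with non-negative weights that vanish on singletons. Let $(\sigma,\omega)$ have the Edwards–Sokal law at $\beta$. By (i) and Cauchy–Schwarz,
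$$\mathbb E\bar F=0,\qquad\mathbb E\bar F^2\ge\frac1{64N^5}.\tag{5.1}$$

Let $e\notin\omega$, and let $\sigma$ be compatible with $\omega+e$. Couple uniform points $x\in B_\omega$ and $x'\in B_{\omega+e}$ by using the same quantile in each coordinate. By monotonicity, $x_{e'}\le x'_{e'}$ for $e'\ne e$, while $x'_e\le x_e$. So $x''=x\vee x'$ equals $x$ at $e$ and $x'$ elsewhere, and $\omega^*(x'')$ is contained in both $\omega^*(x)$ and $\omega^*(x')$.

Give $\omega$ the law $\phi_\beta$ restricted to $\{e\notin\omega\}$. For each of $x,x',x''$, different $\omega$ give disjoint boxes. All conditional odds lie in $[w/2,w]$, so the three points have densities at most $1$, $2/w$ and $2$. Using (ii) twice and then (iii),
$$\mathbb E\big[|\bar F(\sigma,\omega+e)-\bar F(\sigma,\omega)|;\ e\notin\omega,\ \sigma\text{ agrees on }e\big]\preceq e^{-\kappa}.$$
Given $\sigma$, the edges are independent, and $|\bar F|\le n$. The Efron–Stein inequality gives
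$$\mathbb E\,\mathrm{Var}(\bar F\mid\sigma)\preceq e^{-\kappa}.\tag{5.2}$$

**The test function.** Put $f(\sigma)=\mathbb E[\bar F\mid\sigma]$. By (5.1) and (5.2), $\mathrm{Var}(f)\ge N^{-C}$. Let $g_v(\sigma)=\mathbb E[\bar F\mid\sigma,\ v\text{ isolated}]$. It does not depend on $\sigma_v$, because singletons have weight zero. Given $\sigma$, the vertex $v$ is isolated with probability at least $e^{-2\beta\Delta}$. Hence
$$\mathcal E(f)\le\sum_v\mathbb E(f-g_v)^2\le ne^{2\beta\Delta}\,\mathbb E\,\mathrm{Var}(\bar F\mid\sigma)\preceq e^{2\beta\Delta-\kappa}.$$
Thus $\log T_{\rm rel}\ge\kappa-2\beta\Delta-C\log N$. Combined with Lemma 3.2, this yields $\log T_{\rm rel}\ge c\kappa-C\log N$. ∎

The rest of this section proves Proposition 5.1.

### 5.1 Linked sets and the choice of scale

Let $X$ be a set of half-edges of $G$, open or not, and let $X(S)$ count those attached to $S\subseteq V$. We call $X$ *$(\alpha,r)$-linked* in $\omega$ if
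$$d_\omega(S)\le r\quad\Longrightarrow\quad\min\{X(S),X(V\setminus S)\}\le\alpha|X|.$$
Opening edges preserves this property, and closing one edge lowers $r$ by at most one. Set
$$L=\Big\lceil3\log\frac{16M}W\Big\rceil,\quad r_0=\Big\lfloor\frac W{8(L+4)^2}\Big\rfloor,\quad k=\Big\lfloor\frac{r_0}{2L}\Big\rfloor,\quad\theta=e^{\varepsilon/L},\quad b=\theta^{-k}.$$
For $c_0$ small, $b\le e^{-\kappa}$. For $0\le\ell\le L$, put
$$s_\ell=\Big(\frac32\Big)^\ell\frac W8,\qquad\alpha_\ell=\frac1{L+4-\ell},\qquad r_\ell=r_0-2k\ell,\qquad\beta_\ell=\beta-\varepsilon+\frac{\ell\varepsilon}L.$$
Let $f_\ell(\omega)$ be the largest $j\in\{0,\dots,r_0\}$ such that some set of size at least $s_\ell$ is $(\alpha_\ell,j)$-linked in $\omega$. Put $f_\ell=-1$ if there is no such $j$. Lemma 3.1 applies to $f_\ell$.

Suppose that $f_0(\omega)<r_0$. Then any vertex set carrying at least $s_0$ half-edges can be split across at most $r_0$ open edges, with each part carrying at most a fraction $1-\alpha_0$ of its half-edges. Split $V$ recursively until all parts carry fewer than $s_0$ half-edges. The depth is at most $(L+4)^2$. Ordering the vertices along this decomposition gives
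$$\mathrm{cw}(\omega)\le s_0+r_0(L+4)^2\le W/4.$$
Consequently $\phi_{\beta_0}(f_0\ge r_0)\ge\phi_{\beta_0}(\mathrm{cw}\ge W/2)\ge1/(2N)$. On the other hand, $s_L>2M$, so $f_L=-1<r_L$. There is therefore an $\ell<L$ with
$$\phi_{\beta_\ell}(f_\ell\ge r_\ell)\ge\frac1{2N}>\phi_{\beta_{\ell+1}}(f_{\ell+1}\ge r_{\ell+1}).\tag{5.3}$$
Fix this $\ell$. Put $\alpha=\alpha_\ell$, $r=r_\ell-k$ and $\beta_*=\beta_\ell+\varepsilon/(2L)$. The event $\mathcal G=\{f_{\ell+1}<r\}$ is decreasing, and Lemma 3.1 and (5.3) give
$$\phi_{\beta_\ell}(\mathcal G^c)\le\phi_*(\mathcal G^c)\le2b.\tag{5.4}$$

### 5.2 Tangles do not merge

Each $(\alpha,r)$-linked set $X$ with $|X|\ge s_\ell$ induces the family
$$\gamma=\{S\subseteq V:\ d_\omega(S)\le r,\ X(S)\ge(1-\alpha)|X|\}.$$
Let $\Gamma(\omega)$ be the set of families obtained in this way. Each $\gamma$ contains exactly one side of every cut with at most $r$ open edges. Any three of its members intersect, since $\alpha\le1/4$. It contains no singleton, since $\Delta\le s_0/2$.

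These properties define a *tangle of order $r+1$* of the symmetric submodular function $d_\omega$. Such a function on $n$ elements has at most $n$ maximal tangles (see [24] and [16, Section 7]), and hence at most $n$ tangles of a given order. Thus $|\Gamma(\omega)|\le n$.

The unions of clusters that belong to $\gamma$ are closed under intersection. So $\gamma$ contains exactly one cluster $\mathcal C(\gamma)$, and this cluster is not a singleton.

For $\omega\subseteq\omega'$, keeping the members of $\gamma$ with $d_{\omega'}(S)\le r$ defines the *restriction* $\Gamma(\omega)\to\Gamma(\omega')$. Restrictions compose, and the cluster of the restriction of $\gamma$ contains $\mathcal C(\gamma)$.

**Lemma 5.2 (No merging).** *If $\omega\subseteq\omega'$ and $\omega'\in\mathcal G$, then the restriction $\Gamma(\omega)\to\Gamma(\omega')$ is injective.*

*Proof.* Suppose that $X$ and $Y$ induce different tangles in $\omega$ and the same tangle in $\omega'$. Some cut separates their majorities, so $|X\cap Y|\le\alpha(|X|+|Y|)$. Hence
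$$|X\cup Y|\ge(1-\alpha)(|X|+|Y|)\ge s_{\ell+1}.$$
In $\omega'$, every cut with at most $r$ open edges has a side containing at most $\alpha(|X|+|Y|)$ elements of $X\cup Y$. Since $\alpha/(1-\alpha)=\alpha_{\ell+1}$, the set $X\cup Y$ is $(\alpha_{\ell+1},r)$-linked in $\omega'$. This contradicts $\omega'\in\mathcal G$. ∎

### 5.3 Tangles persist

Run the random-cluster dynamics $(\omega_s)$ at $\beta_*$. A *lineage* is a choice of $\gamma_s\in\Gamma(\omega_s)$, constant between jumps, such that at each jump the tangle of the larger configuration is the restriction of the tangle of the smaller one. Let $z_T(\omega,\gamma)$ be the probability, starting from $\omega$, that a lineage from $\gamma$ exists up to time $T$. Put $Z_T(\omega)=\sum_\gamma z_T(\omega,\gamma)\le n$.

Under the monotone coupling, a lineage of the lower chain restricts to a lineage of the upper chain. Therefore
$$z_T(\omega,\gamma)\le z_T(\omega',\gamma')\quad\text{if }\omega\subseteq\omega'\text{ and }\gamma'\text{ is the restriction of }\gamma.\tag{5.5}$$

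**Lemma 5.3 (Persistence).** *With $T_0=1/(16N^3b)$, we have $\phi_*[Z_{T_0}]\ge1/(8N^2)$.*

*Proof.* We build a stationary process that carries a tangle and stays below the dynamics. Let $\mathcal X=\{(\omega,\gamma):\omega\in\mathcal G,\ \gamma\in\Gamma(\omega)\}$. The *height* $h(\omega,\gamma)$ is the largest $j\in\{0,\dots,k\}$ such that $\gamma$ is induced by an $(\alpha,r+j)$-linked set of size at least $s_\ell$. Define on $\mathcal X$ the probability measure
$$\Pi(\omega,\gamma)\propto\phi_{\beta_\ell}(\omega)\,\theta^{h(\omega,\gamma)}.$$
By (5.3) and (5.4), its normalising constant is at least $\theta^k/(4N)$. Hence
$$\Pi(\omega,\gamma)\le4N\phi_{\beta_\ell}(\omega),\qquad\Pi(h=0)\le4N^2b.\tag{5.6}$$

For $e\notin\omega$, match $(\omega,\gamma)$ with $(\omega+e,\gamma')$ when both lie in $\mathcal X$ and $\gamma'$ is the restriction of $\gamma$. By Lemma 5.2, this is a partial matching for each $e$. A state of positive height in which $e$ is open has a partner, whose height is smaller by at most one. Indeed, close $e$ and use the same linked set.

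Define a chain on $\mathcal X$ as follows. At rate one for each $e$, resample within the matched pair according to $\Pi$, and do nothing if the state is unmatched. This chain preserves $\Pi$. At positive height, an update leaves $e$ open with odds at most $\theta$ times its odds under $\phi_{\beta_\ell}$. These are at most its odds under $\phi_*$, because $\theta w(\beta_\ell)\le w(\beta_*)$.

Until its height is zero, the chain can thus be coupled to stay below the $\beta_*$-dynamics started from the same configuration. Restricting its tangle gives a lineage of that dynamics. Started from $\Pi$, the chain reaches height zero by time $T_0$ with probability at most $(1+MT_0)\,4N^2b\le1/2$. Hence $\Pi[z_{T_0}]\ge1/2$.

By (5.6), the mean of $\max_\gamma z_{T_0}(\omega,\gamma)$ under $\phi_{\beta_\ell}$ is at least $1/(8N^2)$, an empty maximum being zero. This maximum is increasing by (5.5), so the same bound holds under $\phi_*$. ∎

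*Proof of Proposition 5.1.* Let $1\le T_1\preceq1$ be a time at which the $\beta_*$-dynamics is within distance $b$ of equilibrium from every start. Such a time exists because $\log(1/b)\le N$. The function $T\mapsto\phi_*[Z_T]$ is non-increasing with values in $[0,n]$. So there is $T\le T_0-T_1$ with
$$\phi_*[Z_T]-\phi_*[Z_{T+T_1}]\le2nT_1/T_0\preceq b.\tag{5.7}$$
Write $z=z_{T+T_1}$, $Z=Z_{T+T_1}$ and $\bar Z=\phi_*[Z_T]$.

While the dynamics stays in $\mathcal G$, Lemma 5.2 shows that lineages are unique and that distinct lineages remain distinct. The Markov property at time $T_1$ gives
$$Z(\omega)\le\bar Z+nb+n\,\mathbb P_\omega(\omega_s\notin\mathcal G\text{ for some }s\le T_1).$$
By (5.4), the last probability has $\phi_*$-mean at most $2b(1+MT_1)$. Thus $\phi_*[(Z-\bar Z)_+]\preceq b$, and with (5.7) we obtain $\phi_*[|Z-\bar Z|]\preceq b$. Define
$$a(\omega,\mathcal C)=\sum_{\gamma:\,\mathcal C(\gamma)=\mathcal C}z(\omega,\gamma),\qquad\mathrm{err}(\omega)=|Z(\omega)-\bar Z|+2n\mathbf 1\{\omega\notin\mathcal G\}.$$
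Then (iii) holds, and (i) follows from Lemma 5.3.

Property (ii) is trivial if $\omega'\notin\mathcal G$. Otherwise the restriction is injective, preserves the sign $\sigma_{\mathcal C(\gamma)}$, and increases $z$. Hence $|F(\sigma,\omega')-F(\sigma,\omega)|\le Z(\omega')-Z(\omega)$, which gives (ii). ∎

## 6 The dynamical transition is local

By Theorem 2.3, it suffices to decide when the cutwidth is linear. In this section, constants may depend on the graph sequence. Let $Y_J(\omega)$ count the vertices in clusters with at least $J$ vertices.

**Lemma 6.1 (Large clusters).** *Let $\beta_1<\beta_2$ and $\zeta=\zeta(\beta_1)>0$. For each fixed $J$, $\phi_{\beta_2}(Y_J>\zeta n/4)\to1$.*

*Proof of Theorem 2.1, subject to Lemma 6.1.* **Part (a).** Choose $\varepsilon$ with $\zeta(\beta+\varepsilon)=0$. At $\beta+\varepsilon$, the cluster of $v$ reaches distance $R$ with probability at most $\langle\sigma_v\rangle_R^+$. By local convergence, the expected proportion of vertices in clusters with more than $J$ edges vanishes as $n\to\infty$ and then $J\to\infty$. By uniform integrability, so does the expected number of open edges in these clusters, divided by $n$. The cutwidth is at most $J$ plus this number of edges. Hence $W(\beta+\varepsilon)=o(n)$, and Theorem 2.3 applies.

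**Part (b).** We use sprinkling, as in [2, 3]. Choose $\beta_c(G_\infty)<\beta_1<\beta_2<\beta-\varepsilon$. The measure $\phi_{\beta-\varepsilon}$ dominates $\omega\cup\xi$, where $\omega\sim\phi_{\beta_2}$ and $\xi$ is an independent percolation with a fixed positive parameter. Condition on $\omega$, and let $B$ be the union of its clusters with at least $J$ vertices. By Lemma 6.1, we may assume that $|B|\ge\zeta n/4$.

If $\mathrm{cw}(\omega\cup\xi)\le\eta n$, then some $S$ has $|S\cap B|=\lfloor|B|/2\rfloor$ and $d_{\omega\cup\xi}(S)\le\eta n$. The set $S\cap B$ is a union of components left after deleting at most $\eta n$ edges from $\omega$. The number of possibilities for it is therefore at most
$$e^{\eta n\Lambda(\eta n)}\,2^{n/J+\eta n}.\tag{6.1}$$
Fix one of them. By expansion and Menger's theorem, $G_n$ contains $cn$ edge-disjoint paths between the two halves of $B$. At least half of them have length at most $2M/(cn)=O(1)$. With probability at least $1-e^{-c_1n}$, at least $c_1n$ of these paths are open in $\xi$, and each of them crosses the cut.

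The constant $c_1$ depends on neither $J$ nor $\eta$. Take $J$ large and $\eta<c_1$ small, so that (6.1) is at most $e^{c_1n/2}$. Then $\mathrm{cw}(\omega\cup\xi)>\eta n$ whp, so $W(\beta-\varepsilon)\ge\eta n/2$ for large $n$. Since also $W\le M=O(n)$, Theorem 2.3 gives both bounds. ∎

*Proof of Lemma 6.1.* The use of concavity here follows [8]. By the GHS inequality [14], $U\mapsto\langle\sigma_v\rangle^U$ is submodular, and it is increasing. Let $U$ contain each vertex independently with probability $q$. Work at $\beta_1$, and let $x_j$ be the expected magnetisation at $v$ when only the points of $U$ within distance $j$ of $v$ are pinned. Put $x_{-1}=0$.

By submodularity, pinning a $q$-random subset of a sphere gains at least $q$ times as much as pinning the whole sphere. Hence
$$x_j-x_{j-1}\ge q\big(\langle\sigma_v\rangle_R^+-x_{j-1}\big)\qquad(0\le j\le R).$$
It follows that $\mathbb E\langle\sigma_v\rangle^U\ge(1-(1-q)^R)\langle\sigma_v\rangle^+_R$. Average over $v$ and take $R$ large. For large $n$, there is then a deterministic $U$ with $|U|\le2qn$ and $\sum_v\phi^U_{\beta_1}(v\leftrightarrow U)\ge3\zeta n/4$.

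At most $Y_J+J|U|$ vertices are connected to $U$, where clusters are taken in $G_n$. For small $q$, we get $\phi^U_{\beta_1}(Y_J\ge\zeta n/2)\ge\zeta/6$. Moreover, $\phi^U_{\beta_1}\le2^{|U|}\phi_{\beta_1}$ pointwise. Lemma 3.1, applied to $Y_J/(2J)$, now gives
$$\phi_{\beta_2}(Y_J\le\zeta n/4)\le\frac6\zeta\,2^{2qn}\exp\Big(-\frac{(\beta_2-\beta_1)\zeta n}{4J}\Big).$$
This tends to zero when $q$ is small enough. ∎

## 7 Preferential attachment models

Constants now depend also on $m$ and $\delta$. Put $\chi=(m+\delta)/(2m+\delta)$, so that $1-\chi=1/(\tau-1)$.

**Proposition 7.1 (Degrees and cycles outside the oldest vertices).** *Let $\delta>0$, $h=\lceil n^{1/\tau}\rceil$ and $H=\{1,\dots,h\}$. There is $c>0$ such that whp*
$$D_H\le Ch\log n,\qquad\mathcal K_H\big(\pi_c+c(\log n)^{-2}\big)\le h(\log n)^5.$$

*Proof of Theorem 2.2, subject to Proposition 7.1.* For (a), the lower bound is Lemma 3.2. For the upper bound, apply Proposition 4.2 with $\varepsilon=c(\log n)^{-2}$. We have $\tanh(\beta+\varepsilon)\le\pi_c+\varepsilon$, and $\Delta_n\le h^2$ whp. So the error is $O(h(\log n)^6)$.

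For (b), we use three results of [12, 18], which are also in [23, Chapters 4–6]:

- the graphs $\mathrm{PA}_n$ converge locally in probability to the Pólya point tree;
- they are whp large-set expanders;
- percolation on that tree survives with positive probability at every parameter above $\pi_c$.

The random-cluster measure dominates percolation with parameter $\tanh\beta$. Hence $\zeta(\beta)>0$ for all $\beta>\beta_c$, and Theorem 2.1(b) applies. ∎

*Proof of Proposition 7.1.* **Pólya urn representation.** We use the description in [4] and [23, Chapter 3]. Let $\psi_1=1$, and let $\psi_v\sim\mathrm{Beta}\big(m+\delta,(2v-3)m+(v-1)\delta\big)$ for $v\ge2$ be independent. Given $\psi$, the edges are independent, and each edge of $u$ goes to $v<u$ with probability $\psi_v\prod_{v<j<u}(1-\psi_j)$. We have
$$\mathbb E\psi_v=\frac{m+\delta}{(2m+\delta)v}\big(1+O(1/v)\big),\qquad\mathbb E\psi_v^2=\frac{(m+\delta)(m+\delta+1)}{(2m+\delta)^2v^2}\big(1+O(1/v)\big).$$
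Also, $\log(1-\psi_v)$ has mean $-\chi/v+O(v^{-2})$ and variance $O(v^{-2})$. Put $\eta=Ch^{-1/3}$. By Kolmogorov's maximal inequality, there is an event $\mathcal A$, determined by $\psi$ and of probability $1-o(1)$, on which each edge of every $u>h$ satisfies
$$\mathbb P(u\to v\mid\psi)\le(1+\eta)\psi_v(v/u)^\chi\quad(h<v<u),\qquad\mathbb P(u\to H\mid\psi)\le(1+\eta)(h/u)^\chi.\tag{7.1}$$

**Degrees.** Since $\mathbb E\psi_v^j\le(Cj/v)^j$, whp $\psi_v\le C(\log n)/v$ for all $v\le n$. By (7.1), the conditional mean degree of each $v>h$ is then at most $C(n/h)^{1-\chi}\log n\le Ch\log n$. A Chernoff bound gives the claim on $D_H$.

**The transfer operator.** Define a matrix indexed by $\{h+1,\dots,n\}$ by
$$\mathsf D(u,v)=u^{-\chi}v^{\chi-1}\mathbf 1\{v<u\},$$
and put $a=\chi-1/2>0$. Its Hilbert–Schmidt norm satisfies $\|\mathsf D\|_{\rm HS}^2\le C\log n$.

Associate each integer $v$ with the interval $(v-1,v]$. Then $\mathsf D$ is dominated by the same kernel on $L^2(h,n)$. In logarithmic coordinates, that operator maps $f$ to the solution $g$ of $g'+ag=f$ vanishing at the left end of an interval of length at most $\log n$. Now
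$$\|f\|^2\ge\|g'\|^2+a^2\|g\|^2\ge\big(a^2+(\log n)^{-2}\big)\|g\|^2,$$
so that
$$\|\mathsf D\|\le a^{-1}\big(1-c_2(\log n)^{-2}\big).\tag{7.2}$$
This gain over $a^{-1}$ is what allows us to include $\beta=\beta_c$.

**Cycles.** Label each step of a cycle $\mathsf O$ or $\mathsf Y$, according to whether it moves to an older or a younger vertex. Use (7.1), drop the indicator of $\mathcal A$, and take expectations over the independent $\psi_v$. A step $\mathsf O$ contributes $\mathsf D$, and a step $\mathsf Y$ contributes its transpose.

A vertex outside $H$ contributes the choice of its outgoing edges on the cycle and a moment of $\psi_v$. Assign to each vertex one of the factors $(2m+\delta)^{-1}$, of which there is one per edge outside $H$. The vertex factor is then an entry of
$$\mathsf M=\frac1{2m+\delta}\begin{pmatrix}m(m+\delta)&(m+\delta)(m+\delta+1)\\ m(m-1)&m(m+\delta)\end{pmatrix}.$$
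Rows give the label of the step entering the vertex and columns the label of the step leaving it, in the order $\mathsf O,\mathsf Y$. The largest eigenvalue $\lambda$ of $\mathsf M$ satisfies $\lambda/a=1/\pi_c$, as in [18].

Sum over vertices and labels. On $\mathcal A$, the expected number of cycles of length $\ell\ge2$ avoiding $H$ is at most
$$C(1+C\eta)^\ell\lambda^\ell\,\|\mathsf D\|_{\rm HS}^2\,\|\mathsf D\|^{\ell-2}.$$
For cycles through the identified vertex $H$, the same bound holds with $\|\mathsf D\|_{\rm HS}^2$ replaced by $\sum_{u>h}(h/u)^{2\chi}\le Ch$. There are at most $mh$ loops.

Since $\eta=o((\log n)^{-2})$, it follows from (7.2) that, for $c$ small,
$$\mathbb E\big[\mathcal K_H(\pi_c+c(\log n)^{-2})\,\mathbf 1_{\mathcal A}\big]\le Ch\sum_{\ell\ge1}\ell\Big(1-\frac{c_2}{2(\log n)^2}\Big)^\ell\le Ch(\log n)^4.$$
Markov's inequality completes the proof. ∎

## 8 Discussion

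**Preferential attachment direction.** Above $\beta_c$, we determine the order of $\log T_{\rm mix}$, but not its constant. It would be interesting to know how this constant vanishes as $\beta\downarrow\beta_c$, and at what distance from $\beta_c$ the collective bottleneck overtakes the largest hub.

**General graph direction.** The powers of $\Lambda$ in Theorem 2.3 are unlikely to be optimal. Because of the shift $\varepsilon$, the theorem also gives little information at temperatures where $W$ changes abruptly. Finally, both of its bounds use rapid mixing of the random-cluster dynamics. This can fail for Potts models, so an extension to them would have to account for first-order transitions.
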